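# The branching law for cohomological representations of U(p,q) and SO(p,q)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine $\operatorname{Hom}_{G'}(\Pi,\pi)$ for all cohomological unitary representations $\Pi,\pi$ of a Gan–Gross–Prasad pair $G\supset G'$ of real unitary or special orthogonal groups. We also determine the Bessel multiplicities in every odd codimension. The answer is an alternating sign rule on the Levi factors of the two representations. It gives the distinguished members of entire Adams–Johnson packets and proves a conjecture of Ørsted and Speh. The main new tool is an exact identity between the multiplicities of translated representations.

## 1. Introduction

Ørsted and Speh [ØS] constructed symmetry breaking operators between discrete series of real hyperboloids. These non-tempered representations lie in Arthur packets with two members. They conjectured that at most one member maps onto a given representation in the corresponding packet of the subgroup.

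Behind this lies a general question: which members of two Arthur packets admit a symmetry breaking operator? Gan, Gross and Prasad [GGP] conjecture an answer for the Langlands packet inside the Arthur packet, and a necessary condition in general. They leave open even the formulation of a precise answer for the entire packet.

To our knowledge, the best previous results are the following.

* The tempered and generic cases over $\mathbb R$ are known, by work of He, Beuzart-Plessis, Xue, Luo and C. Chen [He, BP, X, L, CL, Ch1].
* Kobayashi and Speh settled the case of trivial infinitesimal character for $O(n+1,1)\supset O(n,1)$ [KS1]. They also treated families attached to symmetric spaces [KS2]. Kobayashi found the discrete part of the unitary restriction for hyperboloids [Ko1].
* Over $p$-adic fields, R. Chen, Chong and Wang [CCW] proved existence and uniqueness in the Langlands packets of relevant Arthur parameters, and necessity of relevance for co-tempered parameters. They assume some expected properties of Arthur packets.

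We answer the question for all pairs of Adams–Johnson packets of real unitary and special orthogonal groups. Their members are the modules $A_{\mathfrak q}(\lambda)$ in the good range. Equivalently, they are the irreducible unitary representations with the infinitesimal character of a finite-dimensional algebraic representation [VZ, SR]. Singular infinitesimal characters are not treated.

### 1.1. Multiplicities

Let $V$ be a Hermitian space over $\mathbb F=\mathbb C$ or a quadratic space over $\mathbb F=\mathbb R$. Put $G(V)=U(V)$ or $SO(V)$ respectively. If $V$ has signature $(p,q)$, put $\operatorname{sig}V=p-q$. All representations are Casselman–Wallach representations.

Let $V'$ be a second such space, with
$$e=\operatorname{sig}V-\operatorname{sig}V'\in\{\pm1\}.$$
For representations $\Pi$ of $G(V)$ and $\pi$ of $G(V')$, let $m(\Pi,\pi)=m(\pi,\Pi)$ be the Bessel multiplicity of $\Pi\boxtimes\bar\pi$. When $\dim V=\dim V'+1$, it is the dimension of the space of continuous $G(V')$-invariant sesquilinear forms on $\Pi\times\pi$. In that case
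$$m(\Pi,\pi)=\dim\operatorname{Hom}_{G(V')}(\Pi,\pi^h).$$
Here $\pi^h$ is the Hermitian dual, which is $\pi$ itself when $\pi$ is unitary.

### 1.2. Diagrams

A *unitary block* $B$ consists of a Hermitian space $W$ and a *segment* $\Delta=\{l,l+1,\dots,r\}$ with $\dim W$ elements. It is a *singleton* if $\dim W=1$. Empty unitary blocks may be inserted freely.

An *orthogonal block* consists of a quadratic space $W$ and, if $W$ is indefinite, a character $\varepsilon\in\{1,\operatorname{sgn}\}$ of $\mathbb R^\times$. We put $r=-l=\frac12\dim W-1$. Its segment is $\{l,l+1,\dots,r\}$, which is empty if $\dim W\le1$.

Let $N=\dim V$. A *diagram* $D$ for $V$ is a list of blocks with segments $\Delta_1>\Delta_2>\cdots$ and $V=\bigoplus W_i$, subject to these conditions.

* For $U(V)$, all blocks are unitary and $\Delta_i\subset\mathbb Z+\frac{N-1}2$.
* For $SO(V)$, the last block is orthogonal. The others are unitary, are regarded as real quadratic spaces, and have $\Delta_i\subset(\mathbb Z+\frac N2)\cap[0,\infty)$.

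The diagram defines a $\theta$-stable parabolic subalgebra $\mathfrak q$ with Levi subgroup $\prod G(W_i)$. It also defines a module $A(D)=A_{\mathfrak q}(\lambda)$, whose infinitesimal character is given by the segments. The label $\varepsilon$ distinguishes the two characters of the component group of an indefinite $SO(W)$; it is normalized in (A3) below. For even orthogonal groups we work up to conjugation by $O(V)$, which does not affect $m$.

Every cohomological unitary representation is some $A(D)$. The following two operations do not change $A(D)$.

* Split a definite unitary block into singletons of the same sign.
* Split a definite orthogonal block of dimension $n\ge2$ into a singleton at $\frac n2-1$ and an orthogonal block of dimension $n-2$, both of the same sign as before.

Diagrams related by these operations and their inverses are *equivalent*.

### 1.3. The theorem

Two blocks $B,B'$ of the same kind are *partners* if:

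* one of $W,W'$ is isometric to the sum of the other and a line;
* $\Delta$ and $\Delta'$ have the same midpoint, when both are nonempty;
* $\varepsilon=\varepsilon'$, when both are defined.

Their *string* is $\Delta\cup\Delta'$, an interval in $\frac12\mathbb Z$. Their *sign* is $\operatorname{sig}W-\operatorname{sig}W'=\pm1$.

Diagrams $D,D'$ are *matched* if, after inserting empty blocks, $B_i$ and $B_i'$ are partners for every $i$, the strings are in decreasing order, and **the signs alternate**.

**Theorem 1.** *Let $D,D'$ be diagrams for $V,V'$. Then $m(A(D),A(D'))=1$ if $D,D'$ are equivalent to matched diagrams. Otherwise $m(A(D),A(D'))=0$.*

Splitting two definite partners preserves a matching. So every matching can be made *fine*: each pair of partners either has dimensions $0$ and $1$, or has indefinite larger member. The nonempty strings of a fine matching are the maximal intervals spanned by indefinite blocks, together with the remaining single points. The criterion can therefore be checked by inspection.

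For example, the following diagrams for $U(4,2)\supset U(3,2)$ are matched.

| | first string | second string | third string |
|---|---|---|---|
| $D$ | $U(2,1)$, $\{\frac72,\frac92,\frac{11}2\}$ | $U(1,1)$, $\{\frac12,\frac32\}$ | $U(1,0)$, $\{-\frac52\}$ |
| $D'$ | $U(1,1)$, $\{4,5\}$ | $U(2,1)$, $\{0,1,2\}$ | empty |
| sign | $+$ | $-$ | $+$ |

The proof uses the induction on the largest Langlands exponent introduced by Mœglin and Waldspurger [MW]. That method computes multiplicities of standard modules. The difficulty is to decide when the resulting form descends to the Langlands quotients, and we do this with the identity of §3. Section 7 gives the applications to Arthur packets and to [ØS].

## 2. Known results used

### 2.1. Parabolic induction and multiplicities

Write $\tau\rtimes\sigma$ for normalized induction from $GL_k(\mathbb F)\times G(V_0)$. For $\mathbb F=\mathbb C$ put $|z|=z\bar z$. Define $s(\tau)\in\mathbb R$ by requiring $\tau|\det|^{-s(\tau)}$ to have unitary central character.

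The *Langlands data* of an irreducible $\pi$ are the essentially square-integrable $GL$ factors of its standard module. Let $s(\pi)$ be their largest exponent, with $s(\pi)=0$ for tempered $\pi$. The standard bound on exponents [BW, Ch. IV] gives
$$\pi\text{ is a quotient of }\tau\rtimes\sigma\quad\Longrightarrow\quad s(\tau)\le s(\pi).\tag{1}$$

**(B1)** [Ch2, Theorem 2] Replace the representation $\sigma$ of the smaller group by $|\cdot|^{iy_1}\times\dots\times|\cdot|^{iy_k}\rtimes\sigma$, where $k$ is chosen so that its space becomes larger than the other by one dimension. For real $y_j$ in general position, this does not change $m$.

Thus we can always pass to a *corank-one model*, with either of the two representations on the larger group. These generic inductions preserve irreducibility, unitarity and the Langlands data of positive exponent. They commute with the other parabolic inductions used below.

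**(B2)** [SZ] For irreducible representations, $m\le1$. In particular $m$ is always finite.

**(B3)** [Ch1, §5; Ch2, Theorem 2] Let $\tau$ be a character of $\mathbb F^\times$ or, in the orthogonal case, an essentially discrete series of $GL_2(\mathbb R)$. If $\sigma,\pi$ are irreducible unitary and $s(\tau)\ge s(\pi)$, then
$$m(\tau\rtimes\sigma,\pi)=m(\sigma,\pi).$$
Lemma 4 reproves and refines the inequality $\le$ for characters.

**(B4)** [BP, L] For every pair of tempered Langlands parameters, some pair in their packets, on pure inner forms with the given $e$, has $m=1$. For irreducible tempered $\Pi,\pi$ in corank one, the integral
$$I(v,w)=\int_{G(V')}\langle hv,v\rangle\,\overline{\langle hw,w\rangle}\,dh$$
converges, and is not identically zero precisely when $m(\Pi,\pi)=1$. It is nonnegative [HLS, Appendix].

### 2.2. Translation functors

The *coordinates* of a generalized infinitesimal character form the multiset $\{\lambda_i\}$ for $U(V)$, and $\{\pm\lambda_i\}$ for $SO(V)$. Let $n^\pm_\Pi(t)$ be the multiplicity of $t$ as a coordinate of $\Pi$, with one adjustment: for odd orthogonal groups, add $1$ to $n^+_\Pi(-\frac12)$ and to $n^-_\Pi(\frac12)$. This accounts for the zero weight of the standard representation $E=\mathbb C^N$.

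Take dual bases $x_i,x^i$ of $\mathfrak g$ for the form $\operatorname{tr}(xy)$ in the unitary case, and $\frac12\operatorname{tr}(xy)$ in the orthogonal case. Put
$$X=\sum x_i\otimes x^i+c,\qquad c=\tfrac{N-1}2\ \text{ or }\ \tfrac N2-1\ \text{ respectively}.$$
Let $T^+_t\Pi$ be the generalized $t$-eigenspace of $X$ on $\Pi\otimes E$. Let $T^-_t\Pi$ be the generalized $(-t)$-eigenspace on $\Pi\otimes E^*$.

These are exact functors. By Kostant's theorem on tensor products, $T^\pm_t$ moves one coordinate from $t$ to $t\pm1$, with the symmetric change in the orthogonal case. It kills $\Pi$ if $n_\Pi^\pm(t)=0$. The functors $T^+_{t-1}$ and $T^-_t$ are adjoint on both sides. For real $t$, the $T^\pm_t$ commute with Hermitian duality and with the generic inductions of (B1).

Call a representation *$\Delta$-finite* if it is killed by $T^-_u$ whenever $u,u-1\in\Delta$.

### 2.3. Cohomological induction

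We use standard properties of induction in the good range [V, Chs. 7–8; KV, Chs. VII, VIII, XI]. Fix a block $B$ of $D$, with space $W$ and segment $\Delta$. Replacing the inducing character of $G(W)$ by a variable representation $Y$ defines a functor $\mathcal R_B(Y)$. We measure the coordinates of $Y$ after the usual $\rho$-shift.

**(A1)** On representations with the infinitesimal character of that inducing character, $\mathcal R_B$ is exact and preserves irreducibility. If $Y$ is cohomological, the diagram of $\mathcal R_B(Y)$ is obtained by substituting the diagram of $Y$ for $B$. Such a $Y$ is one-dimensional exactly when its diagram is equivalent to a single block.

**(A2)** In the Grothendieck group, cohomological induction commutes with tensoring by $E$ and $E^*$. Decomposing these under the Levi subgroup gives
$$T^-_tA(D)=0\ \text{ if }t,t-1\in\Delta,\qquad T^+_tA(D)=0\ \text{ if }t\pm1\in\Delta.\tag{2}$$

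For the next statement, exclude the case of a unitary block of $SO(V)$ containing $0$. For $u,u-1\in\Delta$ we have $T^-_u\mathcal R_B(Y)=\mathcal R_B(T^-_uY)$, still in the good range. An irreducible $Y$ is killed by all these $T^-_u$ exactly when its $\tau$-invariant contains every simple root. (In type B, $T^-_{1/2}$ is wall-crossing for the short root. In type D, $T^-_0$ is the sum of the translations to the last two walls.) Hence, for irreducible $Y$,
$$\mathcal R_B(Y)\text{ is }\Delta\text{-finite}\iff\dim Y=1.\tag{3}$$

**(A3)** Suppose $B$ is indefinite, of signature $(p,q)$. Let $B^-$ have signature $(p-1,q-1)$, segment $\Delta\setminus\{l,r\}$, and the same $\varepsilon$ if applicable. Let $D^-$ be $D$ with $B$ replaced by $B^-$. Define $\tau_B$ to be:

* the character $z^r\bar z^{-l}$, for a block of $U(V)$;
* the essentially discrete series of $GL_2(\mathbb R)$ with infinitesimal character $(r,-l)$, for a unitary block of $SO(V)$;
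* the character $\varepsilon|\cdot|^r$, for an orthogonal block.

In all cases $s(B):=s(\tau_B)=\frac12(r-l)$.

Cohomological induction is compatible with standard modules and Langlands quotients [V, §8.2; VZ, §6]. Thus, in the Grothendieck group,
$$\tau_B\rtimes A(D^-)=\mathcal R_B(I_B).\tag{4}$$
Here $I_B$ is the degenerate principal series of $G(W)$, on the space of isotropic lines, that has the inducing character as a quotient. This is its only one-dimensional constituent: for $SO(W)$ the other character is excluded by $K$-types.

The Langlands data of $A(D)$ are the $\tau_B$ obtained by repeating $D\mapsto D^-$ until all blocks are definite. A diagram with only definite blocks gives a discrete series. If $s(B)$ is maximal among the indefinite blocks of $D$, then $s(A(D))=s(B)$ and $A(D)$ is a quotient of $\tau_B\rtimes A(D^-)$.

## 3. A translation identity

Harris, Kobayashi and Speh showed that multiplicities are stable under translations that cross no "fence", that is, do not change the interleaving of the two infinitesimal characters [HKS, KS2, Ko2]. The following identity also applies across fences, on walls, and to reducible representations.

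**Proposition 2.** *Let $\Pi,\pi$ be representations of $G(V),G(V')$ with generalized infinitesimal characters. For every real $t$,*
$$m(T^+_t\Pi,\pi)-m(\Pi,T^-_{t+1/2}\pi)=\bigl(n^+_\Pi(t)-n^-_\pi(t+\tfrac12)\bigr)\,m(\Pi,\pi).\tag{5}$$

Since $m$ is symmetric, the identity also holds with $\Pi$ and $\pi$ exchanged.

*Proof.* Pass to a corank-one model $G\supset G'$ with $\Pi$ on $G$. Replacing $\pi$ by $\pi^h$, we may work with $\operatorname{Hom}_{G'}(\Pi,\pi)$. Write $E=E'\oplus\mathbb Cd$, where $G'$ fixes $d$. Then
$$M:=\operatorname{Hom}_{G'}(\Pi\otimes E,\pi)=M'\oplus M_0,$$
where
$$M'=\operatorname{Hom}_{G'}(\Pi\otimes E',\pi)=\operatorname{Hom}_{G'}(\Pi,\pi\otimes E'^*),\qquad M_0=\operatorname{Hom}_{G'}(\Pi,\pi).$$
These spaces are finite-dimensional. The operator $X$ acts on $M$ by precomposition, and the multiplicity of its eigenvalue $t$ is $\dim\operatorname{Hom}_{G'}(T_t^+\Pi,\pi)$.

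Let $X'$ be the diagonal block of $X$ on $M'$. The orthogonal complement of $\mathfrak g'$ in $\mathfrak g$ has zero $E'\to E'$ block. Hence $X'-c$ is induced by the Casimir tensor $C'$ of $\mathfrak g'$ acting on $\Pi\otimes E'$.

By invariance, precomposition with $C'$ corresponds to postcomposition with $-C'-\omega$ on $\pi\otimes E'^*$. Here $\omega$ is the Casimir eigenvalue of $E'$, namely $N-1$ in the unitary case and $N-2$ in the orthogonal case. If $c'$ is the constant $c$ for $G'$, then $c+c'-\omega=-\frac12$ in both cases. So the multiplicity of the eigenvalue $t$ of $X'$ is $\dim\operatorname{Hom}_{G'}(\Pi,T^-_{t+1/2}\pi)$.

Let $Q(z)$ be the diagonal block of $(z-X)^{-1}$ on $M_0$. The Schur complement formula gives
$$\det Q(z)=\frac{\det(z-X')}{\det(z-X)}.\tag{6}$$

We have $Q(z)=\sum_{k\ge0}y_kz^{-k-1}$, where $y_k\in U(\mathfrak g)^{G'}$ is the $(d,d)$ entry of $X^k$. The algebra $U(\mathfrak g)^{G'}$ is generated by the centres of $U(\mathfrak g)$ and $U(\mathfrak g')$ [Kn]. Thus the $y_k$ commute, and each has a single eigenvalue on $M_0$. This eigenvalue is a universal polynomial in the two infinitesimal characters. Consequently
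$$\det Q(z)=R(z)^{\dim M_0},$$
where the coefficients of the series $R(z)$ are these polynomials.

To compute $R$, take finite-dimensional $\Pi,\pi$ with interlacing, widely spaced coordinates. By the classical branching rules, $\dim M_0=1$ and every translate contributes multiplicity one. So (6) gives
$$R(z)=\frac{\prod_u(z-u+\frac12)^{n^-_\pi(u)}}{\prod_t(z-t)^{n^+_\Pi(t)}}.\tag{7}$$
These infinitesimal characters are Zariski dense, so (7) holds in general. Comparing orders of vanishing at $z=t$ in (6) proves (5). ∎

## 4. Two lemmas

For a segment $\Delta=\{l,\dots,r\}$ put $\Delta^\circ=\{l+\frac12,\dots,r-\frac12\}$. The first lemma says that a block on one side forces a block on the other. Its first assertion is a form of the vanishing theorem of [KS2].

**Lemma 3.** *Let $\Pi=A(D)$ and let $\Delta$ be a segment of $D$. Let $\sigma$ be a possibly reducible representation of $G(V')$ with regular integral infinitesimal character and $m(\Pi,\sigma)\ne0$. Then:*

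1. *Every element of $\Delta^\circ$ is a coordinate of $\sigma$.*
2. *Some $\Delta^\circ$-finite irreducible constituent $\sigma_0$ of $\sigma$ has $m(\Pi,\sigma_0)\ne0$.*

*Proof.* Let $t,t-1\in\Delta$, so that $T^-_t\Pi=0$. Identity (5), with the roles exchanged, gives
$$0\le m(\Pi,T^+_{t-1/2}\sigma)=\bigl(n^+_\sigma(t-\tfrac12)-n^-_\Pi(t)\bigr)m(\Pi,\sigma).$$
Hence $n^+_\sigma(t-\frac12)\ge1$. This proves part 1; in the orthogonal case it suffices to use $t>0$, by symmetry.

Now let $u,u-1\in\Delta^\circ$ and put $t=u-\frac12$. By (2), $T^+_t\Pi=T^-_t\Pi=0$. Regularity and part 1 give $n^+_\Pi(t)=n^-_\sigma(u)$. Indeed, both numbers are $2$ in the orthogonal case with $t\in\{0,-\frac12\}$, and both are $1$ otherwise.

So (5) gives $m(\Pi,T^-_u\sigma)=0$. Applying (5) to the pair $(T^-_u\sigma,\Pi)$ at $u-1$ then gives
$$m(\Pi,T^+_{u-1}T^-_u\sigma)=m(T^-_t\Pi,T^-_u\sigma)=0.$$
In a corank-one model, every invariant form on $\Pi\times\sigma$ therefore vanishes on the image of the counit $T^+_{u-1}T^-_u\sigma\to\sigma$.

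The cokernel of this counit is killed by $T^-_u$, because $T^-_u$ is exact and makes the counit surjective. Thus every invariant form descends to the quotient of $\sigma$ by the sum of these images, and this quotient is $\Delta^\circ$-finite. Some irreducible constituent of it has nonzero multiplicity with $\Pi$. ∎

The second lemma is the orbit argument of [MW, Ch1], with the boundary exponent retained.

**Lemma 4.** *Let $\chi$ be a character of $\mathbb F^\times$ and let $\pi$ be irreducible unitary. Then $m(\chi\rtimes\sigma,\pi)\le m(\sigma,\pi)$ in each of these cases:*

1. *$s(\chi)\ge s(\pi)$.*
2. *$s(\chi)+\frac12=s(\pi)>0$, and $\chi|\cdot|^{1/2}$ is not a Langlands datum of $\pi$.*

*Proof.* Pass to a corank-one model with $\chi\rtimes\sigma$ on $G(V)$. The isotropic lines of $V$ not contained in $V'$ form an open $G(V')$-orbit. Its stabilizer is the group on which $\sigma$ is defined. By Frobenius reciprocity for Schwartz induction [CS], the invariant forms between Schwartz sections on this orbit and $\pi$ form a space of dimension $m(\sigma,\pi)$.

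A form that vanishes on these sections factors through jets of finite order along the isotropic lines in $V'$. The graded pieces of the jet filtration are sums of representations
$$\chi|\cdot|^{1/2}\kappa\rtimes(\text{a restriction of }\sigma),$$
where $\kappa$ is a monomial $x^j$ or $z^j\bar z^k$ with $j,k\ge0$.

Suppose such a piece pairs nontrivially with $\pi$. By Frobenius reciprocity, $(\chi|\cdot|^{1/2}\kappa)^h$ occurs in the normalized Jacquet module of $\pi$. Taking Hermitian duals, $\pi$ is a quotient of $\chi|\cdot|^{1/2}\kappa\rtimes\sigma'$ for some irreducible $\sigma'$.

In case 1 this contradicts (1). In case 2, (1) forces $\kappa=1$. It also forces $s(\sigma')\le s(\pi)$: apply it to the product of $\chi|\cdot|^{1/2}$ with the first Langlands datum of $\sigma'$. So $\chi|\cdot|^{1/2}\rtimes\sigma'$ is a quotient of a standard module having $\chi|\cdot|^{1/2}$ among its data. This contradicts the hypothesis.

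Restriction of forms to the open orbit is therefore injective. ∎

## 5. Discrete series

The following case is known, as part of the tempered Gan–Gross–Prasad theorem. We derive its signs from (7), so that no comparison of conventions is needed.

**Lemma 5.** *Theorem 1 holds when all blocks are definite.*

*Proof.* Split both diagrams completely, and list all their singletons in decreasing order. Put $\Pi=A(D)$ and $\pi=A(D')$, and suppose $m(\Pi,\pi)=1$. Let the $i$-th singleton belong to $D$, with position $t$ and signature $\delta=\pm1$. We claim that
$$\delta=e(-1)^{i-1}.\tag{8}$$

By (5), raising a coordinate, positive in the orthogonal case, preserves $m$ as long as it meets or passes no other coordinate. We may therefore assume that the singletons are far apart. In the orthogonal case we may also assume that the nonzero ones are far from $0$.

Work for a moment with the identity component of $G(V)$ and a constituent $\Pi_\lambda$ of $\Pi$. Then $\Pi_\lambda\otimes E$ is the sum of the inequivalent discrete series $\Pi_{\lambda+\mu}$, where $\mu$ runs over the weights of $E$. Write $E=E^+\oplus E^-$ for the positive and negative parts of the Hermitian form on $E$. Put $\delta_\mu=\pm1$ for the weights of $E^\pm$. Blattner's formula gives an equality of $K$-characters
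$$\Pi_\lambda\cdot(E^+-E^-)=\sum_\mu\delta_\mu\Pi_{\lambda+\mu}.$$
The left side is the signature character of the tensor product form. The $K$-characters on the right are linearly independent. Hence this form is definite of sign $\delta$ on $T^+_t\Pi$.

Now pass to a corank-one model with $\Pi$ on the larger group, and normalize $\langle d,d\rangle=e$. The representations $\Pi$, $\pi$ and $T^+_t\Pi$ remain tempered. The form on $T^+_t\Pi$ is the induced form, so it still has sign $\delta$.

Choose $v,w$ with $I(v,w)>0$, by (B4). Let $P$ be the projection of $\Pi\otimes E$ onto $T^+_t\Pi$. It is a polynomial in $X$, and it is self-adjoint because $t$ is real. Its $(d,d)$ entry $y\in U(\mathfrak g)^{G'}$ acts on the line of invariant forms by $\operatorname{Res}_{z=t}R(z)$.

Put $v'=P(v\otimes d)$. For $h\in G'$ we have $\langle hv',v'\rangle=e\langle hyv,v\rangle$. Integrate this against $\overline{\langle hw,w\rangle}$, and use the positive definite form on $T^+_t\Pi$ to define $I(v',w)$. We obtain
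$$\delta\,I(v',w)=e\,\operatorname{Res}_{z=t}R(z)\;I(v,w).$$

By (7), $R$ has a simple pole at $t$, and exactly $i-1$ real zeros and poles to the right of $t$. Its nonreal zeros and poles come in conjugate pairs. So the residue has sign $(-1)^{i-1}$. Since $I(v',w)\ge0$, this proves (8).

Exchanging $\Pi$ and $\pi$ changes $e$ to $-e$. Thus the $i$-th string has sign $e_i=e(-1)^{i-1}$, whichever diagram it comes from. In the orthogonal case with $k$ singletons, the final sign is $e-2\sum_{i\le k}e_i=e(-1)^k$. So the diagrams are matched.

Conversely, given the infinitesimal characters and $e$, exactly one assignment of signatures is matched. By (B4), some assignment has $m=1$. It must be the matched one. ∎

## 6. Proof of Theorem 1

Put $\Pi=A(D)$ and $\pi=A(D')$. We prove necessity and then sufficiency. Each proof is by induction on the sum of $\min(p,q)$ over all blocks of both diagrams. Lemma 5 is the base case.

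Among the indefinite blocks of both diagrams, choose $B$ with $s(B)$ maximal. In case of a tie, choose a unitary block. By symmetry we may assume that $B$ belongs to $D$. Let $W$ be its space and $\Delta=\{l,\dots,r\}$ its segment, and put $\Pi^-=A(D^-)$. By (A3) and (B3),
$$m(\Pi,\pi)\le m(\tau_B\rtimes\Pi^-,\pi)=m(\Pi^-,\pi).\tag{9}$$

### 6.1. Necessity

Suppose $m(\Pi,\pi)\ne0$. By (9) and induction, there are matched diagrams equivalent to $D^-$ and $D'$.

By Lemma 3, every point of $(l,r)\cap\frac12\mathbb Z$ is a coordinate of $\Pi^-$ or of $\pi$. The points $l$ and $r$ are coordinates of neither. Since strings are intervals, each nonempty string either lies in $(l,r)$ or is disjoint from $[l,r]$. Call the former *inner*. The final string of an orthogonal matching, which may be empty, is counted as inner exactly when $B$ is orthogonal.

The inner blocks on the side of $\Pi^-$ reassemble to $B^-$. Let $W'$ be the sum of the spaces of the inner blocks on the side of $\pi$. These blocks fill $\Delta^\circ$, up to sign if $B$ is orthogonal, so $\dim W'=\dim W-1$.

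By (A1), $\pi=\mathcal R_{B'}(Y)$, where $B'$ has space $W'$ and segment $\Delta^\circ$, and $Y$ is given by these inner blocks. Lemma 3 shows that $\pi$ is $\Delta^\circ$-finite. By (3), $Y$ is one-dimensional. So these inner blocks are equivalent to the single block $B'$.

Let $e_a,\dots,e_b$ be the signs of the inner strings. They alternate.

* If $B$ is unitary, each inner string has an odd number of points, and so does their union. Hence there is an odd number of them, and
$$\operatorname{sig}W-\operatorname{sig}W'=e_a+\dots+e_b=e_a=e_b.$$
* If $B$ is orthogonal, then
$$\operatorname{sig}W-\operatorname{sig}W'=2(e_a+\dots+e_{b-1})+e_b=e_a.$$

In both cases $W$ is the sum of $W'$ and a line. Replacing all inner pairs by the single pair $(B,B')$ preserves alternation, and gives diagrams equivalent to $D$ and $D'$.

It remains to check that $\varepsilon=\varepsilon'$ when $B$ is orthogonal and $B'$ is indefinite. By our choice of $B$, every indefinite unitary block has exponent at most $r-\frac12=s(B')$. Thus $\pi$ is a quotient of $\varepsilon'|\cdot|^{r-1/2}\rtimes\pi^-$, where $\pi^-$ is obtained by replacing $B'$ with $B'^-$. Also, $\varepsilon|\cdot|^r$ is the only Langlands datum of $\Pi$ of exponent $r$.

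If $\varepsilon\ne\varepsilon'$, case 2 of Lemma 4 gives $m(\Pi,\pi)\le m(\Pi,\pi^-)$. But $r-\frac12\in\Delta^\circ$ is not a coordinate of $\pi^-$, so $m(\Pi,\pi^-)=0$ by Lemma 3. This contradiction proves necessity.

### 6.2. Sufficiency

Suppose $D,D'$ are matched. The partner $B'$ of $B$ is the smaller of the two, since otherwise it would be indefinite with larger exponent. Its segment is therefore $\Delta^\circ$.

**Case 1: $B'$ is indefinite.** Replacing $(B,B')$ by $(B^-,B'^-)$ gives matched diagrams. Let $\Pi^-,\pi^-$ be their representations. By induction, $m(\Pi^-,\pi^-)=1$. Work in a corank-one model with $\Pi$ on the larger group, and choose a nonzero intertwining map $S:\Pi^-\to\pi^-$.

By (A3) and Hermitian duality, $\Pi$ embeds in $\tau_B^h\rtimes\Pi^-$. Choose the isotropic subspace defining this induction inside $V'$. The modulus characters of its stabilizers in $G(V)$ and $G(V')$ differ by $|\det|$, and
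$$\tau_{B'}=\tau_B|\det|^{-1/2}.$$
For orthogonal blocks this uses $\varepsilon=\varepsilon'$. Restricting functions to $G(V')$ and applying $S$ therefore gives a $G(V')$-map
$$\Pi\longrightarrow\tau_{B'}^h\rtimes\pi^-=(\tau_{B'}\rtimes\pi^-)^h.$$

This map is nonzero. Indeed, evaluation at the identity is nonzero on $\Pi$, so it has dense image in the irreducible representation $\tau_B^h\boxtimes\Pi^-$.

Thus $m(\Pi,\tau_{B'}\rtimes\pi^-)\ne0$. By Lemma 3, some $\Delta^\circ$-finite constituent of $\tau_{B'}\rtimes\pi^-$ has nonzero multiplicity with $\Pi$. By (3) and (4), the only such constituent is $\pi$.

**Case 2: $B'$ is definite.** Changing the sign of all forms if necessary, assume that $B'$ has signature $(n,0)$ and $B$ has signature $(n,1)$. The blocks $B^-$ and $B'$ are partners with the same sign as $B$ and $B'$. So $m(\Pi^-,\pi)=1$ by induction. By (9) and (4), some irreducible constituent $Y$ of $I_B$ satisfies
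$$m(\mathcal R_B(Y),\pi)\ne0.$$

Every irreducible representation of $U(n,1)$ or $SO(n,1)$ with this infinitesimal character is cohomological and unitary [BW, VI.4]. The diagram of $Y$ has one block $C$ of signature $(j,1)$, with $0\le j\le n$. All its other blocks are positive definite. By §6.1, the diagrams of $\mathcal R_B(Y)$ and $\pi$ admit a fine matching.

All indefinite blocks other than $C$ lie outside $[l,r]$. Hence every string in $[l,r]$, apart from that of $C$, is a single point. The partner of $C$ has signature $(j,0)$, so the string of $C$ has sign $-1$.

If $j<n$, a neighbouring string is a positive singleton of $\pi$. That string also has sign $-1$, which contradicts alternation. So $j=n$ and $Y$ is one-dimensional. By (A3), $\mathcal R_B(Y)=\Pi$.

In both cases $m(\Pi,\pi)\ne0$, and (B2) gives $m(\Pi,\pi)=1$. ∎

## 7. Consequences

### 7.1. Entire Arthur packets

We state the count for unitary groups. An Adams–Johnson parameter $\psi$ is a list of disjoint segments. Its Arthur packet, over all pure inner forms, consists of the $A(D)$ for all choices of signatures $(p_i,q_i)$ on these segments [AJ, AMR]. By (A3), the Langlands packet inside it is given by $|p_i-q_i|\le1$.

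A pair $(\psi,\psi')$ is *relevant* in the sense of [GGP] when its segments can be paired, allowing empty ones, with equal midpoints and lengths satisfying $|n_i-n_i'|=1$.

**Corollary 6.** *Two cohomological representations with nonzero multiplicity lie in the packets of some relevant pair. Conversely, fix $e$ and a relevant pair of Adams–Johnson parameters. Summing over both packets on all spaces with $\operatorname{sig}V-\operatorname{sig}V'=e$, we have*
$$\sum m(\Pi,\pi)=\prod_i\max(n_i,n_i').$$
*Exactly one contributing pair lies in the Langlands packets. Moreover,*
$$\sum(-1)^{\sum_i(p_iq_i+p_i'q_i')}\,m(\Pi,\pi)=\begin{cases}1&\text{if every }\min(n_i,n_i')\text{ is even},\\0&\text{otherwise.}\end{cases}$$

The first assertion is the prediction of [GGP, Conjecture 7.1] that distinction implies relevance. The two formulas address the questions about plain and signed sums raised in the introduction of [GGP].

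*Proof.* The first assertion is immediate from Theorem 1.

Take a contributing pair in the given packets. Each string of its fine matching is a point or is spanned by an indefinite block. It therefore lies in one of the strings of $(\psi,\psi')$. Each of the latter is a union of an odd number of the former. Adding alternating signs shows that the original diagrams are already matched.

So the $i$-th pair must have sign $e(-1)^{i-1}$. We may choose the signature of its smaller block freely, and the larger is then determined. This gives $\max(n_i,n_i')$ choices. Exactly one choice has $|p-q|\le1$ for both blocks.

Finally, suppose the smaller block has signature $(x,y)$ and the added line is positive. Its weight in the signed sum is $(-1)^{xy+(x+1)y}=(-1)^y$. For a negative line the weight is $(-1)^x$. Summing over $x+y=\min(n_i,n_i')$ proves the last formula. ∎

### 7.2. The conjecture of Ørsted and Speh

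Let $G=SO(p,q)$ with $p+q\ge5$, and let $G'$ be the stabilizer of a vector of sign $e$. Let $\Pi_a^\delta$ have the diagram consisting of a singleton at $a$ of sign $\delta$ and an orthogonal block with $\varepsilon=1$. Define $\pi_b^{\delta'}$ for $G'$ in the same way.

For $p,q\ge4$, their restrictions to the identity components are the hyperboloid discrete series with regular infinitesimal character, which is the setting of the conjectures in [ØS, §5]. The representations called $W$ and $W_{as}$ there correspond to $\delta=-1$ and $\delta=+1$.

**Corollary 7.** *We have*
$$\operatorname{Hom}_{G'}(\Pi_a^\delta,\pi_b^{\delta'})\ne0\iff\delta=\delta'=e\operatorname{sgn}(a-b).$$
*The same criterion holds with $G'$ replaced by its identity component. In particular, on any pure inner form, at most one of $\Pi_a^+$ and $\Pi_a^-$ admits a symmetry breaking operator to a given $\pi_b^{\delta'}$, as conjectured in [ØS].*

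*Proof.* The points $a$ and $b$ exceed all other coordinates. So they are the first two strings of any fine matching, with signs $e$ and $-e$ in decreasing order. This is the stated condition. Conversely, when it holds, the orthogonal blocks are partners of sign $e$, and the diagrams are matched.

For the identity component, the Hom space is the sum of the Hom spaces for the twists of $\pi_b^{\delta'}$ by the characters of the component group. Twisting changes only $\varepsilon'$, and the necessary condition does not involve $\varepsilon'$. ∎
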